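\documentclass[10pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem*{theoA}{\textsc{Theorem 1}}
\newtheorem*{theoB}{\textsc{Theorem 2}}
\newtheorem*{prop}{\textsc{Proposition}}
\newtheorem*{lem}{\textsc{Lemma}}
\newtheorem*{lemA}{\textsc{Lemma 1}}
\newtheorem*{lemB}{\textsc{Lemma 2}}
\newtheorem*{coro}{\textsc{Corollary}}
\theoremstyle{definition}
\newtheorem*{defi}{\textsc{Definition}}
\newtheorem*{rema}{\textsc{Remark}}
\newtheorem*{remaA}{\textsc{Remark 1}}
\newtheorem*{remaB}{\textsc{Remark 2}}
\newcommand{\f}{\mathfrak}
\newcommand{\B}{\mathbf}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\oF}{\overline F}

\title[Central descent at inseparable elements]{CENTRAL DESCENT AT INSEPARABLE ELEMENTS\\ OF REDUCTIVE GROUPS OVER $\mathbb F_q((t))$}
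\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a local field of characteristic $p>0$. Let $G$ be the group of $F$--points of a connected reductive group with simply connected derived group and smooth centre, for which $p$ is good. This includes $GL(N)$, its inner forms and the unitary groups, for every $p$. A closed conjugacy class of $G$ need not be semisimple, and Harish--Chandra's descent is then unavailable. We prove that the conjugation action can nevertheless be linearized near every closed class: a single map matches the conjugacy classes and all the invariant distributions with those near $0$ in a product of reductive Lie algebras over finite extensions of $F$. This map involves the derivation $d/dt$, and in general it cannot be chosen analytic. We deduce a local character expansion at every closed element, separable or not.
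\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf 1.1.} --- The local study of the geometric side of the trace formula rests on one reduction, which replaces an arbitrary point of the group by the origin of a smaller Lie algebra. Germ expansions, the regularity of characters and endoscopic transfer are all approached in this way. Over a function field this reduction breaks down, even for $GL(N)$. Lemaire lists the failure among the main obstacles to a local trace formula \cite[1.5]{L3}, and most of \cite{L3} is devoted to it for $GL(N)$. In this paper we remove the obstacle for all the groups described in the abstract.

\medskip
\noindent{\bf 1.2.} --- Let $F$ be a non--Archimedean local field and $\B G$ a connected reductive $F$--group. Let $G$ be $\B G(F)$, or more generally an open subgroup of finite index in it, and let $\f g$ be its Lie algebra. An element of $G$ is called {\it closed} if its conjugacy class is closed for the topology defined by $F$.

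In characteristic zero a closed element $\beta$ is semisimple, and $\f g=\f g_\beta\oplus(1-{\rm Ad}_\beta)\f g$. The set $\beta\exp(\f g_\beta)$ is then a transversal to the class of $\beta$, stable under the centralizer $G_\beta$. It identifies the invariant distributions near $\beta$ with those near $0$ in $\f g_\beta$ \cite{HC1}. A character becomes a linear combination of Fourier transforms of nilpotent orbital integrals \cite{Ho}, \cite[Theorem 16.2]{HC2}.

\medskip
\noindent{\bf 1.3.} --- From now on $F=k((t))$, with $k$ finite of characteristic $p$. An element $\beta\in GL(pd,F)$ such that $\beta^p=t$ is closed without being semisimple. Its centralizer is tangent to its class, and the classes near $\beta$ do not in general meet this centralizer.

For $GL(N)$, Lemaire \cite{L1,L2,L3} introduced a transversal $\beta+\boldsymbol x\f g_\beta$, where $\boldsymbol x$ is a suitable corrector, and claimed that conjugate elements $b\in\f g_\beta$ give conjugate elements $\beta+\boldsymbol xb$. Aizenbud, Gourevitch, Kazhdan and Sayag found a flaw in this method \cite{AGKS}. The claim, which is the lemma of \cite[3.7]{L3}, is in fact false (see \ref{example}). Other work avoids inseparable elements. Rodier \cite{Ro} treats separable elements of $GL(N)$, Adler and Korman \cite{AK} treat tame semisimple elements, and Tsai \cite{Ts} assumes that $p$ does not divide the order of the Weyl group. The integrability of cuspidal characters of $GL(N)$ is obtained in \cite{AGKS,AAGKS} by estimates, which give no expansion. To our knowledge, neither a descent nor a character expansion has been established at non--regular inseparable elements.

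\medskip
\noindent{\bf 1.4.} --- Following Herpel \cite{Her}, we say that $p$ is {\it pretty good} for a connected reductive group if $p$ is good, the centre is smooth, and $p$ does not divide the order of the fundamental group of the derived group. Write $\gamma_s\in\B G(\oF)$ for the semisimple part of $\gamma\in G$. Our only hypothesis is:
\begin{itemize}
\item[(H)] the centralizer of $\gamma_s$ in $\B G$ is connected, and $p$ is pretty good for it.
\end{itemize}
Call $\B G$ {\it standard} if $p$ is good, the centre is smooth and $\B G_{\rm der}$ is simply connected. Then {\it every} element satisfies (H). Indeed the centralizer is connected by Steinberg's theorem, and being pretty good passes to reductive subgroups of maximal rank \cite{Her}.

Submersive maps, and the pull--back $\Psi^*$ of distributions along them, are defined in \ref{subm}. Such maps need not be analytic.

\begin{defi}
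Let groups $G$ and $H$ act analytically on manifolds $X$ and $Y$. A {\it descent} from $(G,X,x)$ to $(H,Y,y)$ is a map $\Psi$, defined near $x$ and submersive at $x$, with $\Psi(x)=y$, such that for every sufficiently small open neighbourhood $\cV$ of $x$:
\begin{itemize}
\item[(i)] two points of $\cV$ are $G$--conjugate if and only if their images are $H$--conjugate;
\item[(ii)] the relation $T|_{\cV}=\Psi^*\theta$ is a bijection between the $G$--invariant distributions $T$ on $G\cdot\cV$ and the $H$--invariant distributions $\theta$ on $H\cdot\Psi(\cV)$.
\end{itemize}
\end{defi}

\begin{theoA}
{\rm (a)} If $\gamma\in G$ satisfies {\rm (H)}, the closure of its class contains a closed element with the same semisimple part.

{\rm (b)} Let $\beta\in G$ be closed and satisfy {\rm (H)}. Put $\f h=\f g/(1-{\rm Ad}_\beta)\f g$. There is a descent $\Psi$ from $(G,G,\beta)$ to $(G_\beta,\f h,0)$ whose differential is the projection $\f g\to\f h$.

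{\rm (c)} There are finite extensions $E_j/F$, connected reductive $E_j$--groups $\B H_j$ and an isomorphism $\f h\simeq\prod_j{\rm Lie}(\B H_j)$, under which $G_\beta$ acts through an open subgroup $H$ of finite index in $\prod_j\B H_{j,\rm ad}(E_j)$. Each $\B H_j$ is a form of a general linear group, an adjoint group in very good characteristic, or a torus.
\end{theoA}

This is an analogue of Luna's slice theorem for rational points, at orbits which are not geometrically closed.

\medskip
\noindent{\bf 1.5.} --- Theorem 1 transfers all orbital integrals near $\beta$, regular or not, to $\f h$ (see \ref{orb}). For characters we obtain the following.

\begin{theoB}
Let $\beta$ and $\Psi$ be as in Theorem 1, and let $\pi$ be a finitely generated admissible complex representation of $G$. There are unique numbers $c_\cO(\pi,\beta)$, indexed by the finitely many nilpotent $G_\beta$--orbits $\cO\subset\f h^*$, such that
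$$
\Theta_\pi=\sum_\cO c_\cO(\pi,\beta)\,\Psi^*\widehat\mu_\cO
$$
as distributions on a neighbourhood of $\beta$. Here $\mu_\cO$ is an invariant measure on $\cO$.
\end{theoB}

If $\B G$ is standard, the conjugates of these neighbourhoods cover $G$. On the regular semisimple set, the expansion carries over to every connected reductive group in good characteristic (\ref{compl}).

\medskip
\noindent{\bf 1.6.} --- Here is the idea, for $GL(pd)$ and $\beta^p=t$. An element $\gamma$ near $\beta$ makes $F^{pd}$ a module over $k[[t,x]]$, with $x$ acting by $\gamma$. This ring is also $k[[x,u]]$, where $u=x^p-t$. The same module is therefore a vector space of dimension $d$ over $k((x))$, with a small endomorphism $u$. In passing from one description to the other, we have changed the field of scalars.

That the modules over $\f o[\gamma]$ depend only on a plane curve singularity is familiar from the work of Laumon \cite{La} and Yun \cite{Y}. Here the two projections of this singularity are used to compare two group actions, together with their topologies and measures. Lemaire's corrector reappears as the derivative $d\beta/dt$, and his construction gives the first order term of ours.

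\medskip
\noindent{\bf 1.7.} --- Section 2 contains generalities. Section 3 carries out the idea above for algebras with involution, and Section 4 reduces Theorem 1 to that case. Section 5 proves Theorem 2; its last step adapts the argument of Howe and Harish--Chandra. We prove no descent theorem at elements which fail (H), and we do not treat weighted orbital integrals.

\section{Descents (generalities)}

\subsection{Submersions}\label{subm}
Manifolds are $F$--analytic. We write $\cM(X)$ for the space of compactly supported {\it smooth} measures on $X$, that is, those with locally constant density in charts. A {\it distribution} is a linear form on $\cM(X)$.

A map $\Psi$ between manifolds is {\it strictly differentiable at $x$}, with differential $D$, if in charts $D$ is additive and Lipschitz, and
$$
\Psi(v)-\Psi(w)=D(v-w)+o(|v-w|)\qquad(v,w\to x).\leqno(1)
$$
We do not require $D$ to be $F$--linear. The chain rule holds.

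We call $\Psi$ {\it regular at $x$} if $D$ has a Lipschitz inverse. On a small ball, $D^{-1}\Psi$ then differs from the identity by a contraction, so it is an isometry onto a ball. Hence $\Psi$ is a local homeomorphism which multiplies Haar measure by a constant, and its inverse is regular.

We call $\Psi$ {\it submersive at $x$} if $D$ is $F$--linear and surjective. Adjoining a linear projection onto $\ker D$ then gives a regular map. Thus, on a small neighbourhood $\cV$ of $x$, the map $\Psi$ is a projection up to a measure preserving homeomorphism. It is open, and $\Psi_*$ maps $\cM(\cV)$ onto $\cM(\Psi(\cV))$. The transpose $\Psi^*$ is injective and extends the pull--back of functions. It respects supports, positivity and local integrability. A composite of descents is a descent.

\subsection{Links}\label{links}
We use a measured form of the Morita equivalence of groupoids. Let $G$ and $H$ be analytic groups acting analytically on $X$ and $Y$. A {\it link} from $(G,X,x)$ to $(H,Y,y)$ consists of a locally compact $G\times H$--space $\cZ$, continuous maps $\pi_X:\cZ\to X$ and $\pi_Y:\cZ\to Y$, a point $o$ above $x$ and $y$, and continuous local sections $r_X$, $r_Y$ through $o$. We require that:
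\begin{itemize}
\item[(a)] $\pi_X$ is a $G$--equivariant principal $H$--bundle over an open subset of $X$, and $\pi_Y$ is an $H$--equivariant principal $G$--bundle over an open subset of $Y$;
\item[(b)] the map $(h,v)\mapsto(g,w)$ defined by $h\,r_X(v)=g\,r_Y(w)$ is regular at $(1,x)$;
\item[(c)] $\Psi=\pi_Y\circ r_X$ is submersive at $x$.
\end{itemize}
A product of links is a link.

\begin{lem}
The map $\Psi$ of a link is a descent.
\end{lem}

\begin{proof}
Both conditions in (i) say that the images of the two points under $r_X$ lie in the same $G\times H$--orbit.

Each bundle structure defines a notion of smooth measure on $\cZ$, through local trivializations and Haar measure on the fibres. Both notions are stable under $G\times H$. By (b) they agree near $o$. For $\cV$ small they therefore agree on
$$
\cZ_\cV=(G\times H)\,r_X(\cV)=\pi_X^{-1}(G\cdot\cV)=\pi_Y^{-1}(H\cdot\Psi(\cV)).
$$
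The maps $\pi_X^*$ and $\pi_Y^*$ identify the two spaces in (ii) with the space of $G\times H$--invariant distributions on $\cZ_\cV$.

Suppose $\pi_X^*T=\pi_Y^*\theta$. Take $m\in\cM(\cV)$, and $m'\in\cM(H)$ of total mass $1$. The measure $m'\otimes m$ on $H\,r_X(\cV)$ has images $m$ on $X$ and $\int h_*\Psi_*m\,dm'(h)$ on $Y$. Hence $T(m)=\theta(\Psi_*m)$. Finally, $T$ and $\theta$ are determined by their restrictions to $\cV$ and $\Psi(\cV)$.
\end{proof}

\subsection{Subgroups of finite index}\label{index}
Consider a link with the following properties:
\begin{itemize}
\item $Y$ is a vector space, $H$ acts linearly, and $y=0$;
\item $H$ is a closed subgroup of $G$, and $(h,h)o=o$ for all $h\in H$;
\item $H=C\Lambda C$, where $C$ is compact and $\Lambda\simeq\mathbb Z^r$ acts diagonalizably on $Y$.
\end{itemize}

\begin{lem}
Let $G'$ be an open subgroup of finite index in $G$, and let $H'=H\cap G'$. Then $\Psi$ is also a descent from $(G',X,x)$ to $(H',Y,0)$.
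\end{lem}

\begin{proof}
There are a compact set $C'\subset H$ and a constant $\kappa$ such that each $h\in H$ is a product $h_n\cdots h_1$ of elements of $C'$ with
$$
|h_i\cdots h_1w|\le\kappa\max(|w|,|hw|)\qquad(w\in Y,\ 1\le i\le n).\leqno(1)
$$
It suffices to see this for $h\in\Lambda$. Join $1$ to $h$ by a lattice path with bounded steps which stays at bounded distance from the segment $[1,h]$ of $\Lambda\otimes\mathbb R$. The absolute value of each eigencharacter is monotone along this segment, and (1) follows.

For $w$ and $hw$ in the domain of $r_Y$, define $c(h,w)\in G$ by $(c(h,w),h)\,r_Y(w)=r_Y(hw)$. This is a continuous cocycle, and $c(h,0)=h$. Let $G''\subset G'$ be an open normal subgroup of $G$. By compactness,
$$
c(h,w)\equiv h\pmod{G''}\leqno(2)
$$
for $h\in C'$ and $w$ small. By (1) and the cocycle relation, there is a ball $\cW$ around $0$ such that (2) holds whenever $w,hw\in\cW$.

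Put $\cZ'=(G'\times H')\,r_Y(\cW)$, an open subset of $\cZ$. By (2), if $(g,h)$ carries one point of $\cZ'$ to another, then $g\in G'$ if and only if $h\in H'$. So $\cZ'$ is a link for $G'$ and $H'$.
\end{proof}

\subsection{Nilpotent elements (recollections)}\label{nilp}
Let $\B H$ be a group of one of the three kinds in Theorem 1(c), over a local field $E$. Its Lie algebra $\f h$ has a nondegenerate invariant form. We use the following results of McNinch \cite{Mc}.
\begin{itemize}
\item[(1)] For $e\in\f h$ nilpotent, there is a cocharacter $\lambda$ defined over $E$ whose grading satisfies $e\in\f h(2)$ and $\ker{\rm ad}_e\subset\f h(\ge0)$.
\item[(2)] There are finitely many nilpotent $\B H(E)$--orbits. Each carries an invariant measure, which is a Radon measure on $\f h$.
\end{itemize}
Taking orthogonal complements in (1) gives $[\f h,e]\supset\f h(>0)$. Statement (2) passes to any open subgroup of finite index in $\B H_{\rm ad}(E)$.

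\section{Central descent near a pure element}

\subsection{The setting}\label{setting}
Let $F'/F$ be a quadratic \'etale algebra, $A$ an Azumaya $F'$--algebra, and $\tau$ an involution of $A$ inducing the nontrivial automorphism of $F'/F$. Put
$$
\f s=\{a\in A:\tau a=a\},\qquad\f u=\{a\in A:\tau a=-a\}.
$$
Multiplication by a unit of $F'$ of trace zero identifies $\f s$ with the Lie algebra $\f u$ of $\B U(A)$. The case $F'=F\times F$ gives $GL(N)$ and its inner forms.

Let $Q\ge1$ be a power of $p$, and let $\beta\in\f s$ satisfy $\beta^Q=t$. Then $E=F[\beta]$ is a field. The centralizer $B$ of $\beta$ in $A$ is an algebra with involution of the same kind over $E$. Put $\f b=B\cap\f s$ and
$$
s(a)=\sum_{i=0}^{Q-1}\beta^ia\beta^{Q-1-i}=({\rm ad}_\beta)^{Q-1}(a).
$$
The algebra $A$ is free over $E\otimes_FE\simeq E[\varepsilon]/(\varepsilon^Q)$, with $\varepsilon$ acting by ${\rm ad}_\beta$. Indeed, over $\oF$ each factor of $A$ becomes $V\otimes V^*$, with $V$ free over $E\otimes\oF$. So $s$ is a $B$--linear map onto $B$, with kernel $[A,\beta]$. As $A=F'\otimes_F\f s$, we get an exact sequence
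$$
0\to B\cap\f u\to\f u\xrightarrow{\ [\,\cdot\,,\beta]\ }\f s\xrightarrow{\ s\ }\f b\to0.\leqno(1)
$$

Choose $\mu\in F^\times$ with $|\mu|\ne1$ whose class generates $F^\times/N(F'^\times)$. Put
$$
G^\sharp=\{g\in A:\tau(g)g\in\mu^{\mathbb Z}\},\qquad H^\sharp=G^\sharp\cap B.
$$
These groups contain the unitary groups of $A$ and $B$ as open subgroups, and they act by conjugation on $\f s$ and $\f b$. By the Skolem--Noether theorem, $G^\sharp$ maps onto the adjoint group $\B{PU}(A)(F)$.

\subsection{A Taylor expansion}\label{taylor}
Fix a submultiplicative ultrametric norm on $A$.

\begin{lem}
There are a constant $C$ and $k$--linear maps $\partial_i:A\to A$ ($i\ge0$), commuting with $\tau$, such that
$$
\partial_0={\rm id},\qquad\partial_n(aa')=\sum_{i+j=n}\partial_i(a)\partial_j(a'),\qquad|\partial_ia|\le C^i|a|,
$$
and $\sum_i\partial_i(f)u^i=f(t+u)$ for $f\in F$.
\end{lem}

\begin{proof}
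The ring $R=F\{u\}$ of convergent power series is local and henselian. The formula $\sigma(f)=f(t+u)$ defines a homomorphism $F\to R$, and $|\partial_if|\le|t|^{-i}|f|$. The $R$--algebras with involution $A\otimes_{F,\sigma}R$ and $A\otimes_FR$ both reduce to $A$ modulo $u$. Their scheme of isomorphisms is smooth, being a torsor under a form of $PGL(n)\rtimes\mathbb Z/2$. So the identity of $A$ lifts to an isomorphism. Define $\sum\partial_i(a)u^i$ as the image of $a\otimes1$. The estimate holds on $F$ and on an $F$--basis of $A$, hence on $A$.
\end{proof}

Define $\partial'_i$ recursively by $\partial'_0={\rm id}$ and $\sum_{i+j=n}(-1)^j\partial_j\partial'_i=0$ for $n\ge1$. Then $|\partial_i'a|\le C^i|a|$. The symmetric pairing
$$
\langle v,w\rangle={\rm Res}\big({\rm Tr}_{F'/F}{\rm Trd}(\tau(v)w)\,dt\big)\in k
$$
identifies $A$ with its continuous $k$--dual. After enlarging $C$, the adjoints $\partial_i^*$ satisfy the same estimate. Since the norm map of $F'/F$ is smooth, Hensel's lemma also gives $\nu\in F'\{u\}$ with
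$$
\nu(0)=1,\qquad\mu\,\nu(u)\,\tau(\nu)(u)=\sum_i\partial_i(\mu)(-u)^i.\leqno(1)
$$

Let $\omega$ be the set of $b\in\f b$ with spectral radius less than $\epsilon$. It is open and $H^\sharp$--invariant. We take $\epsilon<\min(C^{-1},|t|)$, and small enough for $\nu^{\pm1}(b)$ to converge on $\omega$. All the series below converge locally uniformly on $\omega$.

\subsection{A change of scalars}\label{twist}
For $b\in\omega$ and $v,a\in A$, put
$$
v*_ba=\sum_i(-b)^i\,v\,\partial_i(a).
$$
By the Leibniz rule, this is a new right $A$--module structure on the additive group of $A$. We denote this module by $V_b$. Left multiplications by $\beta$ and by $b$ are endomorphisms of $V_b$. Directly from the definitions,
$$
v*_bt=(t-b)v,\qquad va=\sum_ib^i(v*_b\partial_i'a),\qquad\langle v*_ba,w\rangle=\langle v,w*_b\tau a\rangle.\leqno(1)
$$
The $F$--vector space $V_b$ is locally compact. The scalar $t$ acts on it by $t-b$, which scales Haar measure by the same factor as multiplication by $t$ on $A$. Hence $\dim_FV_b=\dim_FA$.

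Let $\rho_{b,w}:A\to V_b$ be the map $a\mapsto w*_ba$, and let $\rho_{b,w}^*$ be its adjoint. Put
$$
(w|w')_b=\rho_{b,w}^*(w')=\sum_i\partial_i^*\big(\tau(w)(-b)^iw'\big).\leqno(2)
$$
By the last identity in (1), $\rho_{b,w}^*$ is $A$--linear. So $\rho_{b,w}^*\rho_{b,w'}$ is left multiplication by $(w|w')_b$. It follows that (2) is an $A$--valued hermitian form on $V_b$, for which $\beta$ is self--adjoint. Moreover
$$
\langle1,(w|w')_b\rangle=\langle w,w'\rangle.\leqno(3)
$$
If $(w|w)_b$ is invertible, then $\rho_{b,w}$ is injective, hence bijective. Its inverse is $v\mapsto(w|w)_b^{-1}(w|v)_b$.

\subsection{The two fibrations}\label{fibr}
Put
$$
\cZ=\{(b,w)\in\omega\times A:(w|w)_b\in\mu^{\mathbb Z}\},\qquad o=(0,1).
$$
Let $\pi_{\f b}(b,w)=b$. Let $\pi_{\f s}(b,w)$ be the unique $\gamma\in A$ such that $\beta w=w*_b\gamma$. We have $\gamma=(w|w)_b^{-1}(w|\beta w)_b$, so $\gamma$ lies in $\f s$ and depends continuously on $(b,w)$. The bijection $\rho_{b,w}$ turns left multiplication by $\gamma$ and by $t$ into left multiplication by $\beta$ and by $t-b$. Therefore:
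\begin{itemize}
\item[(1)] $\rho_{b,w}$ turns $\gamma^Q-t$ into $b$. In particular $b=0$ if and only if $\gamma^Q=t$.
\end{itemize}

For $g\in G^\sharp$, and $h\in H^\sharp$ with $\tau(h)h=\mu^n$, put
$$
g(b,w)=(b,\,w*_bg^{-1}),\qquad h(b,w)=(hbh^{-1},\,h\,\nu(b)^nw).
$$
Left multiplication by $h\nu(b)^n$ is an isomorphism $V_b\to V_{hbh^{-1}}$ which commutes with $\beta$. By \ref{taylor}.(1) and \ref{twist}.(2), it multiplies the hermitian form by $\mu^n$. So these formulas define commuting actions on $\cZ$, and $(h,h)o=o$. The map $\pi_{\f s}$ is $G^\sharp$--equivariant and $H^\sharp$--invariant, and symmetrically for $\pi_{\f b}$.

\begin{lem}
Two points in the same fibre of $\pi_{\f b}$, resp. $\pi_{\f s}$, differ by a unique element of $G^\sharp$, resp. $H^\sharp$. This element depends continuously on the two points.
\end{lem}

\begin{proof}
For $(b,w)$ and $(b,w')$, the element is given by $g^{-1}=(w|w)_b^{-1}(w|w')_b$.

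Suppose that $(b,w)$ and $(b',w')$ have the same image $\gamma$, and write $(w'|w')_{b'}=\mu^n(w|w)_b$. The map $j=\rho_{b',w'}\rho_{b,w}^{-1}$ is the unique $A$--linear map $V_b\to V_{b'}$ which sends $w$ to $w'$. It is a homeomorphism and commutes with $\beta$. By (1), $jb=b'j$. The second identity in \ref{twist}.(1) then shows that $j$ commutes with the {\it ordinary} right multiplications. So $j$ is left multiplication by an element $j(1)\in B^\times$, which depends continuously on the two points.

The map $j$ multiplies the hermitian form by $\mu^n$. By \ref{twist}.(3), this gives $\langle jv,jv'\rangle=\langle v,v'*_b\mu^n\rangle$. By \ref{taylor}.(1), we get
$$
\tau(j(1))\,j(1)=\big(\mu\,\nu(b)\,\tau(\nu(b))\big)^n.
$$
Hence $h=j(1)\nu(b)^{-n}$ lies in $H^\sharp$ and carries $(b,w)$ to $(b',w')$. It is unique because $j$ is.
\end{proof}

\subsection{The main result}\label{main}

\begin{prop}
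An invariant open neighbourhood of $o$ in $\cZ$ is a link from $(G^\sharp,\f s,\beta)$ to $(H^\sharp,\f b,0)$, with the properties of \ref{index}. Its map $\Psi$ has differential $s$, and $\Psi(\gamma)=0$ if and only if $\gamma^Q=t$.
\end{prop}

\begin{proof}
The maps $(b,v,w)\mapsto v*_bw$ and $(b,v,w)\mapsto(v|w)_b$ are strictly differentiable at the points where $b=0$. Indeed the terms of index $0$ and $1$ are so, and the sum of the others has Lipschitz constant $O(|b|)$.

The map $a\mapsto\tau(a)a$ from $A^\times$ to $\f s$ is an analytic submersion at $1$, because $F'$ contains an element of trace $1$. For $b$ small we can thus choose $a(b)$, as an analytic function of $(1|1)_b$, with $a(0)=1$ and $\tau(a(b))\,(1|1)_b\,a(b)=1$. Put
$$
w(b)=1*_ba(b),\qquad r_{\f b}(b)=(b,w(b))\in\cZ,\qquad\Phi=\pi_{\f s}\circ r_{\f b}.
$$
Then $\Phi(b)=a(b)^{-1}\gamma_0(b)a(b)$, where $\gamma_0(b)=(1|1)_b^{-1}(1|\beta)_b$. All these maps are strictly differentiable at $0$. Differentiating the identity $\beta=1*_b\gamma_0(b)$ gives $d\gamma_0(b)=b\,\partial_1\beta$. So $d\Phi(b)\equiv b\,\partial_1\beta$ modulo $[A,\beta]$. Now $s(\partial_1\beta)=\partial_1(\beta^Q)=\partial_1t=1$, whence
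$$
s\circ d\Phi={\rm id}_{\f b}.\leqno(1)
$$

Let $G_1$ be a submanifold of $G^\sharp$ through $1$, with tangent space complementary to $B\cap\f u$ in $\f u$. The map
$$
G_1\times\f b\to\f s,\qquad(g,b)\mapsto g\Phi(b)g^{-1}\leqno(2)
$$
has differential $(y,b)\mapsto[y,\beta]+d\Phi(b)$ at $(1,0)$. By (1) and \ref{setting}.(1), it is regular there. Write its local inverse as $\gamma\mapsto(g(\gamma),\Psi(\gamma))$. Then $d\Psi=s$, and $r_{\f s}(\gamma)=g(\gamma)\,r_{\f b}(\Psi(\gamma))$ is a local section of $\pi_{\f s}$. This gives condition (c) of \ref{links}. Together with the lemma of \ref{fibr}, it also gives condition (a) on $(G^\sharp\times H^\sharp)\,r_{\f b}(\cW)$, for a small ball $\cW$.

In the coordinates (2), the map of condition (b) is
$$
(h,g,b)\mapsto(g\,c(h,b)^{-1},\,b'),\qquad b'=hbh^{-1},\quad c(h,b)=(w(b')\,|\,hw(b))_{b'}.
$$
The map $c$ is strictly differentiable at $(1,0)$, with $c(h,0)=h$ and $c(1,b)=1$. The differential of the map above is therefore $(y',y,b)\mapsto(y-y',b)$, which is a linear isomorphism.

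The decomposition $H^\sharp=C\Lambda C$ follows from the Cartan decomposition of $\B U(B)(E)$, since $\mu^{\mathbb Z}\B U(B)(E)$ has finite index in $H^\sharp$. The last assertion is \ref{fibr}.(1).
\end{proof}

\begin{rema}
The map $\rho_{b,w}$ identifies the order $k[[t,\gamma]]$ with $k[[\beta,b]]$. For $GL(N)$ and $\gamma$ quasi--regular elliptic, the conductors $c_F(\gamma)$ and $c_E(b)$ of \cite{L3} are thus equal. So the normalizing factors $\eta_{\f g}(\gamma)$ and $\eta_{\f b}(\Psi(\gamma))$ of \cite{L3} have constant ratio.
\end{rema}

\subsection{An example}\label{example}
Let $p=2$ and $G=GL(4,F)$. Using $2\times2$ blocks, put $\beta=\left(\begin{smallmatrix}0&t\\1&0\end{smallmatrix}\right)$ and $\dot\beta=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. The map $s$ identifies $\f h$ with $M(2,E)$. For $b=b_0+\beta b_1$ with $b_i\in M(2,F)$, the element $\gamma(b)=\beta+\dot\beta b$ has characteristic polynomial
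$$
Y^2+Y\,{\rm tr}(b_0+Xb_1)+\det(b_0+Xb_1),\qquad Y=X^2+t.
$$
This equals $Y^2$ if and only if
$$
{\det}_E\,b=0\quad\text{and}\quad{\rm tr}_E\,b=\det b_1.\leqno(1)
$$

The nilpotent matrices $b=\varepsilon\left(\begin{smallmatrix}\beta&t\\1&\beta\end{smallmatrix}\right)$, for $\varepsilon\in F^\times$, are all conjugate. But $\gamma(b)$ has characteristic polynomial $Y^2+\varepsilon^2Y$, which depends on $\varepsilon$. Since $\dot\beta\beta$ is one of the correctors allowed in \cite{L3}, this contradicts the lemma of \cite[3.7]{L3}. No analytic change of coordinates repairs it:

\begin{prop}
For this $\beta$, no descent as in Theorem 1(b) is analytic.
\end{prop}

\begin{proof}
Otherwise the inverse of $b'\mapsto\Psi(\gamma(b'))$ is an analytic map $b\mapsto b'=b+b^{(2)}+\cdots$, with $b^{(2)}$ quadratic over $F$. If $b$ is nilpotent, the class of $\gamma(b')$ has $\beta$ in its closure, so $b'$ satisfies (1). Writing $b'=\left(\begin{smallmatrix}x'&y'\\z'&*\end{smallmatrix}\right)$, we get $x'^2+y'z'+x'\det b_1'=0$.

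Take $b=\varepsilon\left(\begin{smallmatrix}x&y\\z&x\end{smallmatrix}\right)$, where $x=x_0+\beta x_1$, the elements $x_0,x_1,y,z$ lie in $F$, and $x^2=yz$. The coefficient of $\varepsilon^3$ gives
$$
yz^{(2)}+zy^{(2)}+xx_1^2=0,
$$
with $y^{(2)},z^{(2)}\in E[x_0,x_1,y,z]$. The quadric $x^2=yz$ is geometrically integral, and its $F$--points are Zariski dense. So the left side is divisible by $x^2+yz$. Setting $y=z=0$, we find that $x^2$ divides $xx_1^2$ in $E[x,x_1]$, which is absurd.
\end{proof}

\section{Central descent: the general case}

\subsection{The semisimple step}\label{ss}
We use Luna's fundamental lemma in characteristic $p$ (\cite{BR}; see also \cite[Theorem 3.14]{AHR}). Let $f:\B X\to\B X'$ be an $F$--morphism of smooth affine varieties, equivariant under a reductive group. Let $x\in\B X(\oF)$. Suppose that $f$ is \'etale at $x$, and that $x$ and $f(x)$ have closed orbits and the same stabilizer. Let $a$ be the image of $x$ in the categorical quotient of $\B X$. The lemma says that, over a Zariski neighbourhood of $a$, the induced map of quotients is \'etale and $f$ is its base change. By the inverse function theorem:
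\begin{itemize}
\item[(1)] if $a$ is $F$--rational, then $f$ is an analytic isomorphism from the set of $F$--points above a small neighbourhood of $a$ onto the set of $F$--points above the image of this neighbourhood.
\end{itemize}

Let $\gamma\in G$ satisfy (H). Put $z=\gamma_s$, and let $\B M$ be its centralizer. For $n$ large, $\B M$ is also the centralizer of the rational semisimple element $z^{p^n}=\gamma^{p^n}$. So $\B M$ is defined over $F$, and so is the decomposition $\f g=\f m\oplus(1-{\rm Ad}_z)\f g$. Put $M=G\cap\B M(F)$. The elements $z$ and $\gamma$ have the same image $a$ in $\B M/\!/\B M$, so $a$ is rational.

Apply (1) to $\B G\times^{\B M}\B M\to\B G$ at the point $[1,z]$. The $G$--orbits in $(\B G/\B M)(F)$ are open, hence closed. Let $\mathcal U\subset\B M(F)$ be the preimage of a small compact open neighbourhood of $a$. Then:
\begin{itemize}
\item[(2)] $G\times^M\mathcal U\to\B G(F)$ is an analytic isomorphism onto an open and closed subset.
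\end{itemize}
In particular, a point $\beta\in\mathcal U$ has a closed $G$--class if and only if it has a closed $M$--class. Projecting along a transversal to $M$ in $G$ tangent to $(1-{\rm Ad}_z)\f g$, we also get a descent from $(G,\B G(F),\beta)$ to $(M,\mathcal U,\beta)$. Its differential is the projection $\f g\to\f m$.

\subsection{Passage to a vector space}\label{log}
By the classification of adjoint groups of type $A$,
$$
\B M_{\rm ad}=\prod_{i\ge1}{\rm Res}_{F_i/F}\B{PU}(A_i)\times\B M_0.
$$
Here $F_i/F$ is separable, $A_i$ is an algebra with involution over $F_i$ as in \ref{setting}, of degree divisible by $p$, and $p$ is very good for $\B M_0$. Let $\f s_i$ be the space of hermitian elements of $A_i$.

\begin{lem}
There are an integer $c\ge0$ and an $\B M_{\rm ad}$--equivariant $F$--morphism
$$
\varphi:\B M\to\f l=\prod_i\f s_i\times\f m_0\times F^c
$$
which is \'etale at $z$.
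\end{lem}

\begin{proof}
We first work over $\oF$. Write $\B M_{\rm ad}=\prod PGL(n_j)\times\B M_0$. Put $\B L=\prod GL(n_j)\times\B M_0$, and let the torus $\B S$ be its centre. The group $\B R=\B M\times_{\B M_{\rm ad}}\B L$ is a central extension of $\B M$ by $\B S$.

The \'etale isogeny $\B M_{\rm sc}\to\B M_{\rm der}$ factors through $\B R_{\rm der}$, so $\B S\cap\B R_{\rm der}$ is \'etale. Hence there is a homomorphism $\B R\to\B S$ whose restriction to $\B S$ is an \'etale isogeny. Let $\B M'$ be the neutral component of its kernel. Then $\B M'\to\B M$ is an \'etale isogeny.

The differential of $\B M'\to\B L$ is surjective. Indeed its image maps onto $\f m_{\rm ad}$, because the centre of $\B M$ is smooth, and it contains $\prod\f{sl}(n_j)\supset{\rm Lie}\,\B S$. This differential is injective on ${\rm Lie}\,\B M'_{\rm der}$. Adjoining suitable characters of $\B M'$, we thus get an \'etale isogeny $\B M'\to\B L\times\mathbb G_m^c$. It identifies $\f m$ with $\f l$ over $\oF$.

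Consider the property, for a group, of having an equivariant morphism $\lambda$ to its Lie algebra which is \'etale at $1$. It passes to \'etale covers. It also passes to the quotient by a finite \'etale central subgroup $\Delta$. To see this, choose an invariant function $f$ equal to $1$ at $1$ and to $0$ on $\Delta\smallsetminus\{1\}$, and use $m\mapsto\sum_{\delta\in\Delta}(f^p\lambda)(\delta m)$.

The property holds for $GL(n)$. It holds for simple groups in very good characteristic, since some isogenous group has a representation with nondegenerate trace form \cite[I.5.3]{SS}, and one projects this representation onto the Lie algebra. So it holds for $\B M$. Translating by the central element $z$, we obtain an equivariant morphism over $\oF$ which is \'etale at $z$.

Write this morphism as $\sum a_j\varphi_j$, with $a_j\in\oF$ and $\varphi_j$ equivariant and defined over $F$. Its Jacobian at $z$ is a nonzero polynomial in the $a_j$. As $F$ is infinite, we may take the $a_j$ in $F$.
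\end{proof}

The point $\varphi(z)$ is fixed by $\B M_{\rm ad}$, and it is rational over the perfect closure of $F$. So its component in $\f m_0$ is zero, and its component in $\f s_i$ is a scalar $\alpha_i$, purely inseparable of some degree $Q_i$ over $F_i$. If $t_i$ is a uniformizer of $F_i$, then $F_i(\alpha_i)=F_i(t_i^{1/Q_i})$.

Choose $P_i\in F_i[X]$ with $P_i(\alpha_i)=t_i^{1/Q_i}$ and $P_i'(\alpha_i)\ne0$. If $Q_i=1$, a translation will do. If $Q_i>1$, take $P_i$ of degree less than $Q_i$. Then $P_i'(\alpha_i)=0$ would force $P_i'=0$, and so $t_i^{1/Q_i}\in F_i(\alpha_i^p)$, which is false. After composing $\varphi$ with the maps $P_i:\f s_i\to\f s_i$, we may assume that
$$
\alpha_i^{Q_i}=t_i.\leqno(1)
$$

Shrink $\mathcal U$ and apply \ref{ss}.(1) to $\varphi$. It becomes an equivariant analytic isomorphism from $\mathcal U$ onto an open and closed subset of $\f l$. The group $M$ acts through its image $\overline M$ in $\B M_{\rm ad}(F)$. This image is open and of finite index, because the centre of $\B M$ is a smooth group of multiplicative type.

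\subsection{Proof of Theorem 1}\label{proof1}
Write the points of $\f l$ as $x=((x_i),x_0,x')$. Let $\mathcal C$ be the closed set defined by $x_i^{Q_i}=t_i$, $x_0=0$ and $x'=\varphi(\gamma)'$.

Let $x\in\mathcal C$. Apply Section 3 to each $x_i$, over the field $F_i$. We obtain $E_i$, $B_i$, $\f b_i$, $G_i^\sharp$, $H_i^\sharp$ and a link. For the action of $\B M_0(F)$ on $Y_0=\f m_0\times F^c$, use the obvious link $\B M_0(F)\times Y_0$, whose map is a translation. The product of these links goes from $(G^\sharp,\f l,x)$ to $(H^\sharp,Y,0)$, where
$$
G^\sharp=\prod G_i^\sharp\times\B M_0(F),\qquad H^\sharp=\prod H_i^\sharp\times\B M_0(F),\qquad Y=\prod\f b_i\times Y_0.
$$
It has the properties of \ref{index}, and $H^\sharp$ is the stabilizer of $x$. The group $G^\sharp$ maps onto $\B M_{\rm ad}(F)$. Let $G'$ be the preimage of $\overline M$. The lemma of \ref{index} gives:
\begin{itemize}
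\item[(1)] a descent from $(\overline M,\f l,x)$ to $(\overline M_x,Y,0)$, whose zero set near $x$ is $\mathcal C$.
\end{itemize}
By \ref{setting}.(1), its differential $s:\f l\to Y$ has kernel $\prod[\f u_i,x_i]$. This is the tangent space to the orbit of $x$.

By (1), the $\overline M$--orbits in $\mathcal C$ are open in $\mathcal C$. They are therefore closed.

Now let $x=\varphi(\gamma)$. The point $\varphi(z)$ lies in the closure of its geometric orbit. By \ref{log}.(1), the elements $e_i=x_i^{Q_i}-t_i$ and $e_0=x_0$ are nilpotent. Let $\lambda$ be the product of the cocharacters attached to them by \ref{nilp}.(1). As $x_i$ commutes with $e_i$, it has only non--negative weights. So $\lambda(t^n)x$ converges as $n\to+\infty$, and the limit lies in $\mathcal C$. Since $\lambda(t^n)\in\overline M$ for $n$ sufficiently divisible, the orbit closure of $x$ meets $\mathcal C$. With \ref{ss}.(2), this proves (a). It also shows that $\varphi(\gamma)\in\mathcal C$ if $\gamma$ is closed.

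Suppose that $\gamma=\beta$ is closed. Compose the descent of \ref{ss}, the isomorphism $\varphi$ and the descent (1). We have $G_\beta=M_\beta$, and this group maps onto $\overline M_x$. So we get a descent from $(G,G,\beta)$ to $(G_\beta,Y,0)$. Its differential
$$
D:\f g\to\f m\xrightarrow{\ d\varphi_\beta\ }\f l\xrightarrow{\ s\ }Y\leqno(2)
$$
is $G_\beta$--equivariant, with kernel $(1-{\rm Ad}_\beta)\f g$. It identifies $\f h$ with $Y$. This proves (b). It also proves (c), with the groups $\B U(B_i)$ over $E_i$, and $\B M_0$ and $\mathbb G_m^c$ over $F$. \qed

\section{Results on the group}

\subsection{Orbital integrals}\label{orb}

\begin{coro}
Suppose that $\B G$ is standard. Let $\beta\in G$ be closed, and let $\cV$ be a small open neighbourhood of $\beta$.
\begin{itemize}
\item[(i)] The classes whose closure contains $\beta$ correspond bijectively to the nilpotent $H$--orbits in $\f h$, and the bijection respects closures.
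\item[(ii)] Every class of $G$ carries an invariant measure $\cO_\gamma$, which is a Radon measure on $G$.
\item[(iii)] There are invariant measures $\cO_{\Psi(\gamma)}$ on the orbits $H\cdot\Psi(\gamma)$ with the following property. For each $f\in C_c^\infty(G\cdot\cV)$ there is $f^{\f h}\in C_c^\infty(H\cdot\Psi(\cV))$ such that $\cO_\gamma(f)=\cO_{\Psi(\gamma)}(f^{\f h})$ for all $\gamma\in\cV$.
\end{itemize}
\end{coro}

\begin{proof}
Since $\Psi$ is continuous and open, it induces a homeomorphism of orbit spaces. This gives (i).

Given $\gamma$, choose a closed $\beta$ in the closure of its class. By (i), \ref{nilp}.(2) and the descent, the class carries an invariant measure which is finite on the compact subsets of $G\cdot\cV$. This measure is unique up to a scalar. By Theorem 1(a), the sets $G\cdot\cV$ attached to the various $\beta$ cover the closure of the class. This gives (ii).

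Let $\cO_{\Psi(\gamma)}$ correspond to $\cO_\gamma$ under the descent. Cutting $f$ into pieces and conjugating them, we may suppose that $f$ is supported in $\cV$. We then take for $f^{\f h}$ the density of $\Psi_*(f\,dg)$.
\end{proof}

Part (iii) is the correct form of the descent of orbital integrals in \cite[1.8]{L3}. Part (ii) was proved for unitary groups in \cite{KP}, and under stronger conditions on $p$ in \cite{Mc}.

\subsection{A vanishing property}\label{van}
Let $\beta$ and $\pi$ be as in Theorem 2, and keep the notation of \ref{proof1}. Let $\theta$ be the invariant distribution near $0$ in $\f h$ which corresponds to $\Theta_\pi$.

The space $\f l$ has a nondegenerate invariant form, given by traces on the $\f s_i$. The transpose of $s$ embeds $\f h^*$ in $\f l$ as the orthogonal of $\prod[\f u_i,x_i]$. This orthogonal is the subspace $Y$ of $\f l$. We thus identify $\f h^*$ with $\f h$, equivariantly, and we write $\cN\subset\f h^*$ for the nilpotent cone.

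\begin{lemA}
If $\xi\in\f h^*\smallsetminus\cN$, the form $\xi\circ D$ does not vanish on the Lie algebra of any parabolic subgroup of $\B G$.
\end{lemA}

\begin{proof}
Otherwise $\eta=\xi\circ D$ is a nonzero unstable vector of $\f g^*$, fixed by $\beta$. We work over $\oF$. By Kempf's theorem \cite{Ke}, there is a parabolic subgroup $\B P$ containing the stabilizer of $\eta$, such that every maximal torus of $\B P$ has a cocharacter $\lambda$ which defines $\B P$ and contracts $\eta$ to $0$.

As $\beta\in\B P$, we may choose this torus through $z$. Then $\lambda$ takes values in $\B M$. Under $\lambda$, the element $\beta$ tends to a limit with semisimple part $z$. The \'etale locus of $\varphi$ is open and invariant and contains $z$, so it contains this limit. We have $\eta|_{\f m}=(d\varphi_\beta)^*\xi$. By equivariance, $\lambda$ therefore contracts $\xi\in\f l$ to $0$. So $\xi$ is nilpotent, a contradiction.
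\end{proof}

Let $L^*\subset\f h^*$ be the product of the Lie algebras of special parahoric group schemes of the $\B H_j$. Each factor is stable under the parahoric subgroup and is graded by a maximal split torus. By the Iwasawa decomposition:
\begin{itemize}
\item[(1)] the filtration defined by a rational cocharacter is also defined by a cocharacter for which $L^*$ is graded.
\end{itemize}
Fix a nontrivial character $\psi$ of $F$, and let $L\subset\f h$ be the lattice dual to $L^*$.

\begin{lemB}
For each compact set $\Sigma\subset\f h^*\smallsetminus\cN$, there are integers $r$ and $m_0$ such that
$$
\theta\big(1_{t^mL}(y)\,\psi(t^{-m-n}\xi(y))\,dy\big)=0\qquad(\xi\in\Sigma,\ n\ge r,\ m\ge m_0).\leqno(2)
$$
\end{lemB}

\begin{proof}
Choose a lattice $\Gamma\subset\f g$ with $D(\Gamma)=L$, and an analytic chart $\log$ at $1\in G$ whose differential is the identity. For $m$ large, $K_m=\log^{-1}(t^m\Gamma)$ is a group. The image under $\Psi$ of Haar measure on $\beta K_m$ is then a Haar measure on $t^mL$.

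Let $P$ run over the minimal parabolic subgroups of $\B G(F)$. There is $m_1$ such that the space of $\pi$ is spanned by vectors each fixed by some $P\cap K_{m_1}$. Indeed $\pi$ is generated by its vectors fixed under an open subgroup $J$. By the Cartan decomposition, every conjugate of $J$ contains such a group, with $m_1$ independent of the conjugate.

The $P$ form a compact family. By Lemma 1 there is thus an $r$ such that $\psi(t^{-r}\xi\circ D)$ is nontrivial on $\Gamma\cap{\rm Lie}\,P$, for all $P$ and all $\xi\in\Sigma$. Choose $R\ge0$ such that $\psi(t^{-r}\xi)$ is trivial on $t^RL$ for $\xi\in\Sigma$. For $N$ large, $\log$ induces an isomorphism $K_N/K_{N+R}\simeq t^N\Gamma/t^{N+R}\Gamma$. It takes the image of $P\cap K_N$ to that of ${\rm Lie}\,P\cap t^N\Gamma$, for every $P$. So
$$
\chi(g)=\psi\big(t^{-N-r}\xi(D\log g)\big)
$$
is a character of $K_N$ which is nontrivial on every $P\cap K_N$. Hence $\int_{K_N}\chi(g)\pi(g)\,dg=0$.

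Take $N=m+n-r\ge m$. By strict differentiability, for $m$ large we have
$$
\Psi(\gamma g)\equiv\Psi(\gamma)+D\log g\pmod{t^{N+R}L}\qquad(\gamma\in\beta K_m,\ g\in K_N).
$$
The function $f(\gamma)=\psi(t^{-m-n}\xi(\Psi(\gamma)))$ on $\beta K_m$ therefore satisfies $f(\gamma g)=f(\gamma)\chi(g)$. So $\pi(f)=0$. The left side of (2) is a multiple of $\Theta_\pi(f\,dg)$.
\end{proof}

\subsection{Proof of Theorem 2}\label{proof2}
We follow the method of \cite{Ho,HC2}. Give $\f h^*$ the norm with unit ball $L^*$. For $\phi\in C_c^\infty(\f h^*)$, put
$$
T_m(\phi)=\theta\big(\widehat\phi(t^{-m}y)\,dy\big).
$$
This is defined as soon as $t^m\,{\rm Supp}\,\widehat\phi$ lies in the domain of $\theta$, and it does not change when $\phi$ is conjugated by $H$. For $m$ large it is defined on all of $C_c(\f h^*/L^*)$.

\begin{lem}
Let $e\in\cN$ have norm $1$. There is a neighbourhood $U$ of $e$ with the following property. For $n$ large and $X\in t^{-n}U$, some convex combination of $H$--conjugates of $1_{X+L^*}$ is invariant under $L^*$ and is supported in $\{X':|X'|<|X|\}$.
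\end{lem}

\begin{proof}
By \ref{nilp}.(1) and \ref{van}.(1), there is a cocharacter $\lambda$ for which $L^*$ is graded and $e\in\f h(>0)\subset[\f h,e]$. Choose a positive power $a$ of $\lambda(t)$ which lies in $H$. Then $|ae|<1$, and $a^{-1}L^*\subset L^*+L^+$ for a lattice $L^+$ of $\f h(>0)$.

Take for $U$ a small ball around $e$ on which $|a\,\cdot\,|<1$. Let $J\subset H$ be a compact open subgroup which preserves $U$ and $L^*$. The average $\phi$ of the $J$--conjugates of $1_{X+L^*}$ is supported in $t^{-n}U$, and is invariant under $J$ and $L^*$.

Each $v\in L^+$ is of the form $[Z,e]$, with $Z$ in a fixed bounded set. For $n$ large, let $h\in J$ be the image of the element with coordinate $t^nZ$ in a chart at $1$. For $X'\in t^{-n}U$,
$$
hX'=X'+v+O(|t^nX'-e|)+O(|t|^n).
$$
The error lies in $L^*$ if $U$ is small and $n$ is large. So $\phi$ is also invariant under $L^+$, and $\phi\circ a^{-1}$ has the required properties.
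\end{proof}

Cover the nilpotent elements of norm $1$ by finitely many such open sets $U$. Let $\Sigma$ be the rest of the unit sphere. Take $r$ so large that, for $n\ge r$, the lemma applies to each $U$, formula \ref{van}.(2) holds for $\Sigma$, and $t^{-n}\Sigma+L^*$ does not meet $\cN$. Let $\mathcal F$ be the finite dimensional space $C(t^{-r}L^*/L^*)$. Let $\mathcal I$ be the space of $H$--invariant linear forms on $C_c^\infty(\f h^*)$ with support in $\cN$. By \ref{nilp}.(2), the $\mu_\cO$ form a basis of $\mathcal I$.

Let $T\in\mathcal I$ and let $m$ be large. Both $T$ and $T_m$ vanish on $1_{X+L^*}$ for $X\in t^{-n}\Sigma$ and $n\ge r$. By the lemma and induction on $|X|$:
\begin{itemize}
\item[(1)] if $T$ and $T_m$ agree on $\mathcal F$, they agree on $C_c(\f h^*/L^*)$.
\end{itemize}

Let $\mathcal F_0\subset\mathcal F$ be the subspace killed by $\mathcal I$. Each $\phi\in\mathcal F_0$ is a finite sum of functions $\phi_1\circ h-\phi_1$, with $h\in H$, and of a function $\phi_2$ whose support does not meet $\cN$. Fix $n$ large, and write $\phi_2$ as a combination of functions $1_{\xi+t^nL^*}$ with $\xi$ in its support. Lemma 2 of \ref{van}, applied to this support, gives $T_m(\phi_2)=0$ for $m$ large. So $T_m(\phi)=0$ for $m$ large.

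As $\mathcal F_0$ is finite dimensional, we may fix a large $m$ such that $T_m$ kills $\mathcal F_0$. Then $T_m$ agrees on $\mathcal F$ with some $T\in\mathcal I$. By (1), the restriction of $\theta$ to $t^mL$ is the Fourier transform of a dilate of $T$, and this dilate lies in $\mathcal I$. Applying $\Psi^*$ gives the expansion.

By \ref{nilp}.(1), multiplication by a suitable power of $t$ preserves each $\cO$, and so rescales $\mu_\cO$. A combination of the $\widehat\mu_\cO$ which vanishes near $0$ is therefore zero. This proves the uniqueness. \qed

\subsection{Complements}\label{compl}

\begin{remaA}
Let $e_m$ be the projector of $\pi$ onto its $K_m$--fixed vectors. Theorem 2 gives a formula in which $\Psi$ does not appear: for $m$ large,
$$
{\rm trace}\big(\pi(\beta)e_m\big)=\sum_\cO c_\cO(\pi,\beta)\,\mu_\cO(t^{-m}L^*).
$$
For $G=GL(N,F)$, the $\widehat\mu_\cO$ are locally integrable by Howe's formula \cite{Ho,Ro}. So Theorems 1 and 2 also restore the integrability theorem of \cite{L1}.
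\end{remaA}

\begin{remaB}
Let $\B G$ be any connected reductive group for which $p$ is good, and let $\pi$ be an irreducible smooth representation of $\B G(F)$. After inflating $\pi$ to a $z$--extension, we may suppose that $\B G_{\rm der}$ is simply connected. Embed $\B G$ in a group $\B G^+$ which has the same derived group and whose centre is a torus. Then $\B G^+$ is standard.

By \cite{Hen}, $\pi$ is contained in the restriction of an irreducible representation of $\B G^+(F)$. The space of $\pi$ is stable under the centre of $\B G^+(F)$, and under any open subgroup which fixes one of its nonzero vectors. So $\pi$ extends to a representation $\pi'$ of an open subgroup of finite index in $\B G^+(F)$.

At a regular semisimple element $\gamma$, the character of either representation is the trace of the finite rank operator obtained by averaging the conjugates of $\pi(\gamma)$ over a compact open subgroup \cite{HC3}. Further averaging does not change this trace. So the two character functions agree on the regular semisimple set of $\B G(F)$. Theorem 2 for $\pi'$ thus gives an expansion of the character function of $\pi$ near a conjugate of any given element.
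\end{remaB}

\end{document}
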